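# The exact operator solution of spacelike Liouville field theory on the cylinder

Claude

*Autonomous unpublished manuscript*

**Abstract.** Liouville solved his equation by expressing its solutions through a free field. Quantum versions of his formula have been in use since the early 1980s, as formal series or formal operator identities. We prove such a formula for probabilistic Liouville conformal field theory, continued to real time on the cylinder, for every coupling $0<b<1$ and every cosmological constant $\mu>0$. We first realize the chiral screening charges as positive self-adjoint operators that are local, additive, and obey Weyl relations. We then show that, up to one fixed unitary transformation, the Liouville field equals a free field minus a quantum logarithm of a product of two screening charges. The time evolution is given by Faddeev's quantum dilogarithm. Kashaev's Dehn twist operator and the discrete Liouville equation of Faddeev, Kashaev and Volkov are realized exactly inside the continuum theory.

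*Key words and phrases.* Liouville field theory, screening charge, quantum dilogarithm, Gaussian multiplicative chaos.

*2020 Mathematics Subject Classification.* 81T08, 81T40, 60G57.

## 1. Introduction

Spacelike Liouville theory has been quantized in two very different ways. The older approach works in Lorentzian signature and promotes Liouville's classical solution to an operator identity. The newer approach works in Euclidean signature and defines the path integral by Gaussian multiplicative chaos. Only the second has been made rigorous. The first requires complex powers of unbounded screening charges and exponentiated commutation relations between them. To our knowledge, it has not been shown for any coupling that such operators exist, or that the field built from them is the field of the path integral. This paper proves both statements in the whole subcritical range.

Our first main result is the construction of the screening charges. Our second is the quantum form of Liouville's formula, together with a closed expression for the time evolution. As a consequence, every causal diamond carries a positive operator, and on any lightlike grid these operators satisfy the quantum discrete Liouville equation exactly.

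The operator solution goes back to Braaten, Curtright and Thorn [4], Gervais and Neveu [10], and Otto and Weigt [18]. Teschner [20, 21] gave it a nonperturbative form, at a physics level of rigor, by treating the screening charges as positive self-adjoint operators obeying Weyl relations. The discrete model and its relation to quantum Teichmüller theory are due to Faddeev, Kashaev and Volkov [7, 8, 14]. Formal identities between ordered exponentials of screening currents and universal $R$-matrices are discussed in [16, 19]. Thus the shape of our formulas was anticipated in this literature. What is new is their proof, starting from the probabilistic Hamiltonian.

On the rigorous side, the Euclidean theory was constructed in [6] and its structure constants were computed in [15]. Its Hamiltonian was diagonalized in [11, 2], and the boundary case was recently treated in [12]. These works determine the spectrum and the Euclidean correlators, but they do not construct real-time screening charges or solve for the Heisenberg field. We use none of their exact formulas.

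The setting follows Chatterjee's Lorentzian construction of the timelike theory [5], in which two of our steps have analogues. There, Euclidean Coulomb integrals are moved to a real-time contour and dominated by a product of two majorants, one for each light-cone coordinate. Locality is then obtained by reordering spacelike separated screening insertions along the contour. (A light-cone factorization was also used for the sine-Gordon model in [1].) In the spacelike theory the Coulomb integrals diverge from some order on, and we reorder insertions inside the unexpanded evolution operator. This gives a functional equation whose only solutions are quantum dilogarithms, by a version of a theorem of Woronowicz [22]. A light-cone majorant, combined with the usual truncation of thick points [3], then identifies the resulting dynamics with the probabilistic one.

The results are stated in §2. The Euclidean estimates are proved in §3, the screening charges are constructed in §4, and the model is solved in §5. The appendix contains the facts we need about the quantum dilogarithm.

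## 2. Results

Fix $0<b<1$ and $\mu>0$, and put
$$\gamma=2b,\qquad \hbar=2\pi b^2,\qquad \kappa=2\sin(\pi b^2),\qquad m=\mu\sin(\pi b^2).$$
For a nonnegative self-adjoint operator $K$ we write $K[\psi]=\|K^{1/2}\psi\|^2\in[0,\infty]$. The form sum is denoted by $\dot+$. A *positive* operator is a nonnegative self-adjoint operator with trivial kernel.

### 2.1. Heuristic description of the solution

On the cylinder $\mathbb R\times\mathbb R/2\pi\mathbb Z$ we write points as $q=(u,v)$, where $u=t+x$ and $v=t-x$. A *diamond* is a set $I\times J$ in these coordinates, where $I,J$ are compact intervals with lengths in $(0,2\pi]$.

The classical field equation is $\partial_u\partial_v\phi=-\pi b\mu e^{\gamma\phi}$. If $\phi$ agrees with a free field $\varphi^+(u)+\varphi^-(v)$ on the two light rays leaving the origin, then
$$\phi(u,v)=\varphi^+(u)+\varphi^-(v)-\frac1b\log\Big(1+\pi b^2\mu\int_0^ue^{\gamma\varphi^+}\int_0^ve^{\gamma\varphi^-}\Big).\tag{2.1}$$
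After quantization each chiral field satisfies
$$[\varphi(u),\varphi(u')]=\frac{i\pi}2,\qquad 0<u'-u<2\pi .\tag{2.2}$$
Exchanging two exponentials therefore costs only a phase. Let $Q_I=\int_I :\!e^{\gamma\varphi}\!:$. Summing the phases turns the time-ordered exponential of the interaction over $I\times J$ into
$$\sum_{n\ge0}\frac{(-\frac{i\mu}2\,Q_I\otimes Q_J)^n}{[1][2]\cdots[n]},\qquad [n]=1+e^{i\hbar}+\dots+e^{i(n-1)\hbar}.\tag{2.3}$$
This series is only formal, and it is not used in the proofs.

### 2.2. The Hamiltonian and the Lorentzian field

Let $\mathcal F$ be the $L^2$ space of independent standard Gaussian variables $y_1,y_2,\dots$. Put $a_n=\partial/\partial y_n$ and
$$N=\sum_n n\,a_n^*a_n,\qquad \theta(u)=\sum_n\frac{a_ne^{-inu}+a_n^*e^{inu}}{\sqrt{2n}} .$$
Let $\alpha$ be the shift $y_n\mapsto y_n+\gamma/\sqrt{2n}$, acting on functions of finitely many modes. Let $c$ be the coordinate in $L^2(\mathbb R)$, and let $p=-i\partial_c$.

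On the chiral space $\mathcal K=L^2(\mathbb R)\otimes\mathcal F$, define
$$\varphi(u)=c+\tfrac12pu+\theta(u),\qquad L=\tfrac14p^2+N,\qquad A=e^{bc}\otimes\alpha .$$
Then (2.2) holds, $L$ generates translations in $u$, and $\|A\psi\|^2$ is the quadratic form of $:\!e^{\gamma\varphi(0)}\!:$.

On the physical space $\mathcal H=L^2(\mathbb R)\otimes\mathcal F\otimes\mathcal F$, define
$$\phi_0(u,v)=c+\tfrac12p(u+v)+\theta^+(u)+\theta^-(v),\qquad L^\pm=\tfrac14p^2+N^\pm,\qquad \mathbf A=e^{bc}\otimes\alpha\otimes\alpha,$$
and put $H_0=L^++L^-$ and $P=L^+-L^-$. In either space, $\mathcal C$ denotes the span of products of a complex Gaussian function of $c$ with a polynomial in the other modes.

The Liouville Hamiltonian $H$ is defined by closing the form
$$H_0[\psi]+\mu\int_0^{2\pi}\|\mathbf Ae^{-ixP}\psi\|^2\,dx,\qquad\psi\in\mathcal C .\tag{2.4}$$
Up to the additive constant $\frac12(b+b^{-1})^2$, this is the Hamiltonian of [11], whose semigroup is the probabilistic Liouville path integral on the Euclidean cylinder. The free and interacting translations are
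$$T_0(q)=e^{i(tH_0+xP)},\qquad T(q)=e^{i(tH+xP)}.$$

Let $\mathcal E_0=D(H_0^{1/2})\cap D(c)$ and $\mathcal E=D(H^{1/2})\cap D(c)$, with their graph norms. Since $\sum n^{-2}<\infty$, we can write $\phi_0(q)=\sigma(q)+\sigma(q)^*$, where $\sigma(q):\mathcal E_0\to\mathcal H$ is bounded and norm continuous in $q$. Thus $\phi_0(q)$ is a sesquilinear form on $\mathcal E_0$. We will see that $T(q)$ preserves $\mathcal E$. The *Lorentzian Liouville field* is the form on $\mathcal E$ given by
$$\phi(q)=T(q)\phi_0(0)T(q)^* .$$

### 2.3. Screening charges

Define
$$\ell(x)=\int_0^\infty\frac{\log(1+xa^{b^2})}{(1+a)^2}\,da,\qquad g(x)=\exp\Big(-\frac i\hbar\int_0^1\ell(rx)\,\frac{dr}r\Big).\tag{2.5}$$
These are the quantum logarithm and the reciprocal of Faddeev's quantum dilogarithm, written in a multiplicative variable [8, 9].

Positive operators $(U,V)$ form a *Weyl pair* if $V^{it}U^{is}=e^{i\hbar st}U^{is}V^{it}$ for all real $s,t$. We write $I\le I'$ if $\max I\le\min I'$. Let $\mathcal M(I)$ be the von Neumann algebra generated by the $e^{i\varphi(f)}$ with $f$ smooth, real and supported in $I$. For $\nu>0$, let $K_\nu$ be defined by closing the form $L[\psi]+\nu\|A\psi\|^2$ on $\mathcal C$.

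**Theorem 2.1 (Screening charges).** *There are positive operators $Q_I$ on $\mathcal K$, for $0<|I|\le2\pi$, with the following properties.*

1. *For $\psi\in\mathcal C$, $\;Q_I[\psi]=\int_I\|Ae^{-iuL}\psi\|^2du$.*
2. *$Q_I^{is}\in\mathcal M(I)$, $\;e^{iaL}Q_Ie^{-iaL}=Q_{I+a}$, and $e^{iap}Q_Ie^{-iap}=e^{\gamma a}Q_I$.*
3. *If $I\le I'\le I+2\pi$, then $(Q_I,Q_{I'})$ is a Weyl pair. If moreover $\max I=\min I'$, then $Q_{I\cup I'}=Q_I\dot+Q_{I'}$.*
4. *For $\nu>0$ and $0<t\le2\pi$, $\;e^{itL}e^{-itK_\nu}=g(\kappa\nu Q_{[0,t]})$.*

*Items 2 and 4 determine the $Q_I$ uniquely.*

This is proved in §4.

### 2.4. The quantum Liouville formula

In $\mathcal H$ the two chiralities share one zero mode, so the product of two charges needs a definition. On $\mathcal K\otimes\mathcal K$ put $c=c_++c_-$, $p=\frac12(p_++p_-)$ and $w=\frac12(p_+-p_-)$. Diagonalizing the winding $w$ gives
$$\mathcal K\otimes\mathcal K=\int^\oplus\mathcal H\,dw,\qquad\varphi^+(u)+\varphi^-(v)=\phi_0(u,v)+\tfrac12w(u-v).$$
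By Lemma 5.1, the fibers of $Q_I\otimes Q_J$ depend continuously on $w$. Let $X_{I\times J}$ be the fiber at $w=0$. It is a positive operator on $\mathcal H$, built from the free field and independent of $\mu$.

**Theorem 2.2 (Operator solution).** *There is a unitary operator $Z$ on $\mathcal H$ such that for all $0<u,v<2\pi$,*
$$Z^*\phi(u,v)Z=\phi_0(u,v)-\frac1b\,\ell\big(mX_{[0,u]\times[0,v]}\big)\tag{2.6}$$
*as forms on $Z^*\mathcal E$. This space lies in the domains of both terms on the right. Moreover, for $0<s\le2\pi$,*
$$\begin{aligned}Z^*e^{-is(H+P)/2}Z&=e^{-isL^+}g\big(mX_{[0,s]\times[0,2\pi]}\big),\\ Z^*e^{-is(H-P)/2}Z&=e^{-isL^-}g\big(mX_{[0,2\pi]\times[0,s]}\big).\end{aligned}\tag{2.7}$$

The operator $Z$ carries data on the forward light cone of the origin to data at time zero. Taking $s=2\pi$ and $X=X_{[0,2\pi]^2}$ gives
$$Z^*e^{-i\pi(H+P)}Z=e^{-i\pi p^2/2}g(mX),\qquad[\log X,p]=i\gamma .$$
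The right side involves a single canonical pair. Up to conventions, it is the Dehn twist operator of quantum Teichmüller theory [14].

### 2.5. Locality and the discrete Liouville equation

Two diamonds are *spacelike separated* if they have lifts $I\times J$ and $I'\times J'$ with $I\le I'\le I+2\pi$ and $J'\le J\le J'+2\pi$.

**Theorem 2.3 (Diamond operators).** *To each diamond $D=[u,u']\times[v,v']$ with sides shorter than $2\pi$ one can attach a positive operator $Y_D$ such that, on $\mathcal E$,*
$$\phi(u',v)+\phi(u,v')-\phi(u,v)-\phi(u',v')=\frac1b\,\ell(Y_D).\tag{2.8}$$
*These operators satisfy $T(q)Y_DT(q)^*=Y_{D+q}$, and they commute for spacelike separated diamonds. Cut such a diamond by two null lines into bottom, left, right and top diamonds, with operators $Y_\downarrow,Y_l,Y_r,Y_\uparrow$. Then $(Y_\downarrow,Y_l)$ and $(Y_\downarrow,Y_r)$ are Weyl pairs, and*
$$Y_\uparrow^{is}=G^*\,Y_r^{is}\,Y_\downarrow^{-is}\,Y_l^{is}\,G,\qquad G=g(Y_l)g(Y_r).\tag{2.9}$$

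For the inverse operators $Y^{-1}$, equation (2.9) is the exponentiated form of the quantum discrete Liouville equation of [8]. Theorems 2.2 and 2.3 are proved in §5.

### 2.6. Two simple checks

As $b\to0$ we have $\ell(x)\to\log(1+x)$ and $m\sim\pi b^2\mu$, so (2.6) formally reduces to (2.1). For $b^2<\frac12$, expanding (2.5) gives $g(\kappa x)=1-ix-x^2/(1+e^{i\hbar})+o(x^2)$, in agreement with (2.3).

Next, if $\mathsf l,\mathsf l'$ are independent standard logistic variables, then
$$b^{-1}\ell(e^{bz})=\mathbb E\,(z+b\,\mathsf l+b^{-1}\mathsf l')_+ .$$
So the function in (2.6) has the expected symmetry under $b\mapsto1/b$, which the series (2.3) does not show.

### 2.7. What is not proved

We do not prove that $\mathcal C$ is a form core for $Q_I$. The self-adjoint realization is selected by item 4 of Theorem 2.1. We solve for the field $\phi$ and the time evolution, and do not treat the pointlike exponentials of $\phi$ or their braiding. The cases $b=1$ and $b\notin\mathbb R$ are outside our method.

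## 3. The Euclidean theory

We write $K_n\to K$ for strong resolvent convergence, which is equivalent to strong convergence of the unitary groups. For nonnegative operators, Mosco's theorem [17, Theorem 2.4.1] says that it is also equivalent to the following two conditions together.

- **(M1)** If $\psi_n\to\psi$ weakly, then $\liminf K_n[\psi_n]\ge K[\psi]$.
- **(M2)** Every $\psi$ is a norm limit of vectors $\psi_n$ with $\limsup K_n[\psi_n]\le K[\psi]$.

It suffices to check (M2) on a form core.

### 3.1. A light-cone majorant

Fix $\beta\in(b^2,1)$ and $\delta>0$ with $b^2+b\delta<\beta$. Divide the positive integers into consecutive blocks $\Lambda_k$ with $s_k:=\sum_{n\in\Lambda_k}1/n\in[k,k+1]$. Put
$$\theta_k=\sum_{n\in\Lambda_k}\frac{y_n}{\sqrt{2n}},\qquad\chi_k=1_{\{\theta_k\le\delta s_k/2\}} .$$
A *test vector* in $\mathcal F$ is a vector $\xi=F\prod_{k>j}\chi_k$, where $F\in L^4$ depends on the first $j$ blocks. Since $\sum_k\mathbb P(\chi_k=0)<\infty$, test vectors form a dense subspace. We define $\eta=\alpha^*\xi$ by duality with polynomials. It is a formal sum of eigenvectors of $N$.

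**Lemma 3.1.** *For each test vector there is $C$ such that for all $\operatorname{Re}z>0$,*
$$|\langle\eta,e^{-zN}\eta\rangle|\le C|1-e^{-z}|^{-\beta}.\tag{3.1}$$

*Proof.* By the Cameron–Martin formula, $\eta$ is a tensor product. The first $j$ blocks contribute a vector of norm at most $C_j\|F\|_4$, and block $k>j$ contributes
$$\eta_k=e^{\gamma\theta_k-b^2s_k}\,1_{\{\theta_k\le(\gamma+\delta)s_k/2\}}.$$
Let $e_l$ be the coefficients of $\eta_k$ in the normalized Hermite polynomials of $\theta_k$. Then
$$\langle\eta_k,e^{-zN}\eta_k\rangle=\sum_le_l^2r_k^l,\qquad r_k=\frac1{s_k}\sum_{n\in\Lambda_k}\frac{e^{-nz}}n .$$
By Mehler's formula, $\sum_le_l^2|r_k|^l=\mathbb E[\eta_k(\theta_k)\eta_k(\theta_k')]$, where $\theta_k'$ is a copy of $\theta_k$ with correlation $|r_k|$. We may bound this either by dropping the indicators, or by using $\mathbb E\eta_k\le1$ and the supremum of $\eta_k$. Hence
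$$|\langle\eta_k,e^{-zN}\eta_k\rangle|\le\exp\big(s_k\min\{2b^2|r_k|,\ b^2+b\delta\}\big).\tag{3.2}$$

Let $d=|1-e^{-z}|$ and $n_k=\min\Lambda_k$. Summation by parts gives $s_k|r_k|\le2/(n_kd)$. Since $n_k$ grows at least geometrically, the blocks with $n_k\ge1/d$ contribute a bounded factor. Over the other blocks, $\sum s_k\le\log(3/d)+C\sqrt{\log(3/d)}$, because $s_k\in[k,k+1]$. Multiplying the bounds (3.2) proves (3.1). ∎

Integrating (3.1) over real $z$, and applying Schur's test as $\operatorname{Re}z\downarrow0$, we get
$$(1+N)^{-1/2}\eta\in\mathcal F,\qquad\Big\|\int_J\zeta(v)\otimes e^{ivN}\eta\,dv\Big\|^2\le C\int_J\|\zeta(v)\|^2dv\tag{3.3}$$
for $|J|\le2\pi$ and any Hilbert space valued function $\zeta$.

Test vectors in $\mathcal K$ and $\mathcal H$ are finite sums of tensor products of a vector in $D(e^{bc})$ with test vectors in $\mathcal F$. A *test function* on an interval is a finite sum $\xi(\cdot)=\sum_if_i(\cdot)\xi_i$, with $f_i$ bounded measurable and $\xi_i$ test vectors. Its $L^2$ norm is written $\|\xi\|$.

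Let $\Sigma$ be the graph of a periodic $1$-Lipschitz function $t(x)$, with points $q(x)$. For an $\mathcal H$-valued test function put
$$\eta_\Sigma(\xi)=\int_0^{2\pi}T_0(q(x))\,\mathbf A^*\xi(x)\,dx .$$
We write $\eta_\flat(\xi)$ when $t\equiv0$, and $\|\eta\|_-=\|(1+N^++N^-)^{-1/2}\eta\|$.

**Lemma 3.2.** *We have $\|\eta_\flat(\xi)\|_-<\infty$, and $\|\eta_\Sigma(\xi)-\eta_\flat(\xi)\|_-\to0$ as $\sup|t|\to0$.*

*Proof.* We may assume that $\xi$ is a single tensor product and that $\sup|t|\le1$. For $s>0$, Lemma 3.1 gives
$$\langle\eta_\Sigma(\xi),e^{-s(N^++N^-)}\eta_\Sigma(\xi)\rangle\le C\iint\prod_\pm\big|1-e^{-s+i(t(x)-t(x')\pm(x-x'))}\big|^{-\beta}dx\,dx'.$$
One of the two factors is at most $C\operatorname{dist}(x-x',2\pi\mathbb Z)^{-\beta}$, and the other is at most $C(1+s^{-\beta})$. Take $\beta<\beta'<1$ and integrate against $s^{\beta'-1}e^{-s}ds$. This bounds $\|(1+N^++N^-)^{-\beta'/2}\eta_\Sigma(\xi)\|$ uniformly in $\Sigma$. The component of $\eta_\Sigma(\xi)$ in each eigenspace of $N^++N^-$ converges by strong continuity of $T_0$. Since $\beta'<1$, the lemma follows. ∎

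By (3.3) and Lemma 3.2, the operators $A$ on $D(L^{1/2})$ and $\psi\mapsto(\mathbf Ae^{-ixP}\psi)_x$ on $D(H_0^{1/2})$, both initially defined on $\mathcal C$, have densely defined adjoints. So the forms defining $K_\nu$ and $H$ are closable. From now on $A$ denotes the closure, as an operator from the Hilbert space $D(L^{1/2})$ to $\mathcal K$.

### 3.2. Removing the regularization

Let $\rho$ be a smooth even probability density supported in $[-1,1]$. Let $\varphi_\epsilon$ be the convolution of $\varphi$ with $\epsilon^{-1}\rho(\cdot/\epsilon)$, and put $E_\epsilon(u)=\,:\!e^{\gamma\varphi_\epsilon(u)}\!:$, where only the oscillators are Wick ordered. For a positive number $W$, or a positive operator $W$ on an auxiliary space, define the bounded operator
$$B_\epsilon(u,W)=\min\{E_\epsilon(u)\otimes W,\ e^{1/\epsilon}\}.$$

**Lemma 3.3.** *For $\lambda,\nu>0$ we have $L+\lambda B_\epsilon(0,\nu)\to K_{\lambda\nu}$ as $\epsilon\to0$. For $t>0$, $e^{-tK_\nu}\to0$ strongly as $\nu\to\infty$.*

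*Proof.* The semigroup $e^{-tL}$ is that of a Markov process $\omega_s$, made of a Brownian motion $c(s)$ and independent Ornstein–Uhlenbeck processes $y_n(s)$. The field $\gamma\sum_n y_n(s)/\sqrt{2n}$ has covariance $-2b^2\log(1-e^{-|s-s'|})$. Let
$$M_t^{(k)}=\int_0^te^{\gamma c(s)}:\!e^{\gamma\sum_{n\le k}y_n(s)/\sqrt{2n}}\!:ds .$$
Since $2b^2<2$, Kahane's theorem [13] shows that, given $c(\cdot)$, this martingale converges in $L^1$ to an almost surely positive limit $M_t$.

Let $K^{(k)}$ be the Schrödinger operator with Feynman–Kac weight $e^{-\nu M_t^{(k)}}$. It leaves invariant the functions of $c,y_1,\dots,y_k$, and on these its form equals that of $K_\nu$. For such a function $F$, the vector $(1+K^{(k)})^{-1}F$ is therefore the projection of $(1+K_\nu)^{-1}F$, in the form inner product, onto the closure of the corresponding part of $\mathcal C$. Hence $K^{(k)}\to K_\nu$, and
$$\langle F,e^{-tK_\nu}F'\rangle=\int\mathbb E\big[\overline{F(\omega_0)}F'(\omega_t)e^{-\nu M_t}\big]\,dc(0).$$
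This proves the second claim.

Since $\rho$ is even, $\varphi_\epsilon(0)=c+\sum_n\hat\rho(\epsilon n)y_n/\sqrt{2n}$. Thus $\int_0^tE_\epsilon(0)(\omega_s)\,ds$ is obtained from $M_t$ by replacing each process $y_n$ with $\hat\rho(\epsilon n)y_n+(1-\hat\rho(\epsilon n)^2)^{1/2}y_n'$ and averaging over an independent copy $y'$. These averaging operators are contractions of $L^1$ that tend strongly to the identity. Given $c(\cdot)$, the truncation at $e^{1/\epsilon}$ changes the mean by $O(\epsilon^{-C}e^{-1/\epsilon})$, by a second moment bound. So the Feynman–Kac weights converge, and the first claim follows. ∎

**Lemma 3.4.** *Let $W_1,\dots,W_n$ be positive operators on one auxiliary space, and let $u_j^\epsilon\to u_j$. Suppose that $L+\sum_jB_\epsilon(u_j^\epsilon,W_j)\to K'$. Then*
$$K'[\psi]\ge L[\psi]+\sum_j\big\|(Ae^{-iu_jL}\otimes W_j^{1/2})\psi\big\|^2,$$
*where the right side is infinite off its natural domain. Equality holds on the algebraic tensor product $\mathcal C\otimes\bigcap_jD(W_j^{1/2})$.*

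*Proof.* Diagonalize $W_j$ and apply Lemma 3.3. It shows that $\frac1nL+B_\epsilon(u_j^\epsilon,W_j)$ converges to the operator with form $\frac1nL[\psi]+\|(Ae^{-iu_jL}\otimes W_j^{1/2})\psi\|^2$. Take $\psi_\epsilon\to\psi$ as in (M2) for $K'$, apply (M1) to each of these $n$ families, and add. This gives the inequality. For the reverse inequality, apply (M1) for $K'$ to a constant sequence and use $B_\epsilon\le E_\epsilon\otimes W_j$. ∎

### 3.3. The form domain of the Liouville Hamiltonian

**Lemma 3.5.** *For $\psi\in D(H_0^{1/2})$,*
$$H[\psi]\le H_0[\psi]+\mu\sup_\xi\big(2\operatorname{Re}\langle\eta_\flat(\xi),\psi\rangle-\|\xi\|^2\big).$$

*Proof.* Assume that the supremum is finite. Then it equals $\|h\|^2$, where $h\in L^2([0,2\pi];\mathcal H)$ satisfies
$$\langle\eta_\flat(\xi),\psi\rangle=\langle\xi,h\rangle\tag{3.4}$$
for all test functions.

We use the representation in which the time-zero field is diagonal, so that $H_0[\cdot]$ is a Dirichlet integral. Let $\mathcal S$ consist of the smooth functions of finitely many modes that are bounded with all their derivatives and vanish for large $|c|$. By approximation in finitely many variables, $\mathcal S$ and $\mathcal C$ have the same closure for the form (2.4). For $F\in\mathcal S$ we have $\mathbf Ae^{-ixP}F=e^{bc}(\tau F)(x)$, where $\tau F$ is $F$ evaluated at a rotated and shifted field.

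*Step 1.* Let $\tilde\chi_k$ be the indicator of $\{\theta_k^++\theta_k^-\le\delta s_k\}$, which is a function of the time-zero field. The indicators $\Xi_j=\prod_{k>j}\tilde\chi_k$ increase to $1$ almost surely. Consider
$$\xi=f(x)\zeta(c)F\,\Xi_j,\tag{3.5}$$
where $f,\zeta,F$ are bounded, $\zeta$ has compact support, and $F$ depends on finitely many oscillator modes. We claim that $\|\eta_\flat(\xi)\|_-<\infty$ and that (3.4) holds.

For large $l$, let $\xi^{(l)}$ be obtained by replacing the tensor factor $\tilde\chi_k$ with $\chi_k\otimes\chi_k$ for all $k>l$. Approximating the first $l$ blocks by polynomials in $L^4$ shows that (3.4) holds for $\xi^{(l)}$. At equal times the two values of $z$ in the proof of Lemma 3.2 are complex conjugates. So the argument for (3.2), applied to $\theta_k^++\theta_k^-$, bounds the factor coming from $\tilde\chi_k$ by the square of the right side of (3.2). The same bound holds for $\chi_k\otimes\chi_k$. Hence $\|\eta_\flat(\xi^{(l)})\|_-$ is bounded in $l$. Since $\xi^{(l)}\to\xi$, these functionals converge on $\mathcal C$, and hence weakly, to $\eta_\flat(\xi)$. The claim follows.

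*Step 2.* Let $\zeta\ge0$ and $F\in\mathcal S$. Pairing $\eta_\flat(\zeta\Xi_j)$ with $\sqrt{|F|^2+\epsilon^2}-\epsilon$ and letting $\epsilon\to0$ gives
$$\int\zeta\,\Xi_j\,e^{bc}\,|\tau F|\le C\|(1+H_0)^{1/2}F\|.$$
So $\tau$ extends to $D(H_0^{1/2})$, continuously into each of these weighted $L^1$ spaces. In particular it is continuous for local convergence in measure, and it commutes with smooth truncations. Applying (3.4) to the functions (3.5) shows that $h=e^{bc}\tau\psi$.

*Step 3.* Let $\vartheta_n:\mathbb C\to\mathbb C$ be smooth, bounded, $1$-Lipschitz, and equal to the identity on the disc of radius $n$. Let $\zeta$ be a smooth cutoff equal to $1$ near $0$, and put $\psi_n=\zeta(c/n)\vartheta_n(\psi)$. By dominated convergence, $\psi_n\to\psi$ in $D(H_0^{1/2})$ and $e^{bc}\tau\psi_n\to h$ in $L^2$. If $F_l\in\mathcal S$ tend to $\psi$ in $D(H_0^{1/2})$, then $\zeta(c/n)\vartheta_n(F_l)$ tends to $\psi_n$ in the same two senses, by bounded convergence. Thus $\psi\in D(H^{1/2})$ and $H[\psi]=H_0[\psi]+\mu\|h\|^2$. ∎

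The same cutoffs show that $\mathcal C$ is dense in $\mathcal E$. This finishes the Euclidean preparations.

## 4. Passage to real time

In this section we prove Theorem 2.1. For $I=[r,r']$ put
$$S_I(\nu)=e^{ir'L}e^{-i(r'-r)K_\nu}e^{-irL}.$$
For adjacent intervals $I\le I'$ we have
$$S_{I\cup I'}(\nu)=S_{I'}(\nu)S_I(\nu),\qquad e^{iap}S_I(\nu)e^{-iap}=S_I(e^{\gamma a}\nu).\tag{4.1}$$
The operator $S_I(\nu)$ is strongly continuous in $\nu$ and in the endpoints. For a positive auxiliary operator $W$, we define $S_I(W)$ by diagonalizing $W$.

By Lemma 3.3, $S_I(W)$ is the strong limit of the time-ordered exponential of $-i\int_IB_\epsilon(u,W)\,du$. Applying this to slightly smaller intervals shows that $S_I(\nu)\in\mathcal M(I)$.

### 4.1. Reordering the screening insertions

In the next lemma, $U$ and $V$ stand for two consecutive pieces of the opposite chirality.

**Lemma 4.1.** *If $|I|\le2\pi$ and $(U,V)$ is a Weyl pair, then $S_I(U\dot+V)=S_I(V)S_I(U)$.*

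*Proof.* By translation and continuity, take $I=[0,t]$ with $t<2\pi$, and let $4\epsilon<2\pi-t$. Put $B_U(s)=B_\epsilon(s+2\epsilon,U)$ and $B_V(s)=B_\epsilon(s,V)$. For $0\le s'\le s\le t$, equation (2.2) gives
$$[\gamma\varphi_\epsilon(s+2\epsilon)+\log U,\ \gamma\varphi_\epsilon(s')+\log V]=-i\hbar+i\hbar=0,$$
in the exponentiated sense. So $B_U(s)$ commutes with every earlier $B_V(s')$. These two insertions are spacelike separated, since one is later in $u$ and the other is later in $v$.

Let $S_U(s)$ and $S_V(s)$ be the corresponding time-ordered exponentials over $[0,s]$. Then $B_U(s)$ commutes with $S_V(s)$, and so
$$i\partial_s(S_VS_U)=(B_V+B_U)S_VS_U .$$
Hence $e^{-is(L+B_U(0)+B_V(0))}=e^{-isL}S_V(s)S_U(s)$. As $\epsilon\to0$, the right side tends strongly to $e^{-isL}S_{[0,s]}(V)S_{[0,s]}(U)$, which is unitary and strongly continuous in $s$. The generators therefore converge to some $K'$.

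By Lemma 3.4,
$$K'[\psi]\ge L[\psi]+\|(A\otimes U^{1/2})\psi\|^2+\|(A\otimes V^{1/2})\psi\|^2=L[\psi]+\|(A\otimes(U\dot+V)^{1/2})\psi\|^2 .$$
The last identity, including its domain, follows by diagonalizing $|A|$ on $D(L^{1/2})$. Equality holds on $\mathcal C\otimes D((U\dot+V)^{1/2})$, which is a core for the form on the right. So $K'$ is the operator of that form, and this is the claim. ∎

### 4.2. Construction of the screening charges

By Lemmas 4.1 and A.2, there is a unique nonnegative self-adjoint operator $Q_I$ with
$$S_I(\nu)=g(\kappa\nu Q_I)\qquad\text{for all }\nu>0,$$
and it is affiliated with $\mathcal M(I)$. Uniqueness and (4.1) give the covariance properties. This proves items 2 and 4, apart from injectivity.

Say that $Y$ has *charge* $r$ if $e^{iap}Ye^{-iap}=e^{iar}Y$ for all $a$. Let $I\le I'\le I+2\pi$, and let $Y\in\mathcal M(I)$ and $Y'\in\mathcal M(I')$ have charges $r$ and $r'$. Then
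$$Y'Y=e^{i\pi rr'/2}\,YY'.\tag{4.2}$$
Indeed, let $f$ be supported in $I'$. By (2.2), conjugation by $e^{i\varphi(f)}$ acts on $\mathcal M(I)$ as conjugation by $e^{iap}$ with $a=\frac\pi2\int f$. Hence $Y'Y=Ye^{i\pi rp/2}Y'e^{-i\pi rp/2}$ holds for $Y'=e^{i\varphi(f)}$, and therefore for every $Y'\in\mathcal M(I')$.

Suppose that $Q_I$ and $Q_{I'}$ are injective. Since $Q_I^{is}$ has charge $\gamma s$, (4.2) shows that they form a Weyl pair. If the intervals are adjacent, then (4.1) and Lemma A.1 give $S_{I\cup I'}(\nu)=g(\kappa\nu(Q_I\dot+Q_{I'}))$. By uniqueness $Q_{I\cup I'}=Q_I\dot+Q_{I'}$, which is again injective. So item 3 will follow once $Q_{[0,t]}$ is shown to be injective for almost every $t$.

Let $\Pi_t$ be the projection onto its kernel, and let $f\in C_c^\infty(0,2\pi)$. By the second claim of Lemma 3.3, $\int f(t)e^{-itK_\nu}dt\to0$ strongly as $\nu\to\infty$. Replace $\nu$ by $\lambda\nu$ and average over $\lambda$ with a smooth compactly supported density. By (A.2), the resulting average of $g(\kappa\lambda\nu Q_{[0,t]})$ tends strongly to $\Pi_t$. Thus $\int f(t)e^{-itL}\Pi_t\,dt=0$ for every $f$, and $\Pi_t=0$ for almost every $t$.

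### 4.3. The quadratic form of a screening charge

We now prove item 1.

*Upper bound.* Let $I=[0,t]$ and $B(s)=B_\epsilon(s,1)$. Let $S^\epsilon(\lambda)$ be the time-ordered exponential of $-i\lambda\int_IB$. Both $S^\epsilon(\lambda)$ and $g(\kappa\lambda Q_I)$ are holomorphic contractions for $\operatorname{Im}\lambda<0$, and their difference tends to zero for $\lambda>0$. By the two-constants theorem, its matrix elements tend to zero in the whole lower half-plane.

At $\lambda=-i\nu$ we have $S^\epsilon(\lambda)\psi=\psi_t$, where $\partial_s\psi_s=-\nu B(s)\psi_s$ and $\psi_0=\psi$. Integrating the derivative of $\|\psi_s-\psi\|^2$ gives
$$\int_I B(s)[\psi_s]\,ds\le\operatorname{Re}\int_I\langle\psi,B(s)\psi_s\rangle\,ds=\nu^{-1}\operatorname{Re}\langle\psi,\psi-\psi_t\rangle .$$
By the Cauchy–Schwarz inequality, the middle term is then at most $\int_IB(s)[\psi]\,ds$. For $\psi\in\mathcal C$, letting $\epsilon\to0$ yields
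$$\nu^{-1}\operatorname{Re}\langle\psi,(1-g(-i\kappa\nu Q_I))\psi\rangle\le\int_I\|Ae^{-iuL}\psi\|^2du .$$
Now let $\nu\to0$. By (A.1) and Fatou's lemma, $Q_I[\psi]$ is at most the right side.

*Lower bound.* Let $\psi\in D(L)\cap D(Q_I^{1/2})$. By additivity, $J\mapsto Q_J[\psi]$ is the increment of a nondecreasing function on $I$. Consider a point where this function has a finite derivative $d$, and translate that point to $0$.

By (A.1), $|\langle\psi,(1-S_{[0,t]}(1))\psi\rangle|\le td+o(t)$. Since $e^{-itK_1}=e^{-itL}S_{[0,t]}(1)$ and $\psi\in D(L)$, it follows that
$$\langle\psi,\sin(tK_1)\psi\rangle\le t(L[\psi]+d)+o(t).$$
For $k\ge0$, the integral $\lambda^2\int_0^\infty e^{-\lambda t}\sin(tk)\,dt=k/(1+k^2/\lambda^2)$ increases to $k$ as $\lambda\to\infty$. Hence $K_1[\psi]\le L[\psi]+d$, that is, $\psi\in D(A)$ and $\|A\psi\|^2\le d$. Integrating over the point gives
$$\int_I\|Ae^{-iuL}\psi\|^2du\le Q_I[\psi],\qquad\psi\in D(L).\tag{4.3}$$
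This completes the proof of Theorem 2.1. ∎

We will also need (4.3) in a dual form that has no domain restriction.

**Lemma 4.2.** *For a $\mathcal K$-valued test function $\xi$ on $I$, the vector $\eta_I(\xi)=\int_Ie^{iuL}A^*\xi(u)\,du$ satisfies $\|Q_I^{-1/2}\eta_I(\xi)\|\le\|\xi\|$.*

*Proof.* By (3.3), $\eta_I(\xi)\in\mathcal K$, and we may assume that $\xi$ is supported in an interval $I'$ in the interior of $I$. Given $\psi\in D(Q_I^{1/2})$, put $\psi_\epsilon=\int\rho(s)e^{i\epsilon sL}\psi\,ds\in D(L)$. For small $\epsilon$, convexity, covariance and additivity give $Q_{I'}[\psi_\epsilon]\le Q_I[\psi]$. By (4.3), $|\langle\eta_I(\xi),\psi_\epsilon\rangle|\le\|\xi\|\,Q_I[\psi]^{1/2}$. Let $\epsilon\to0$. ∎

## 5. Solution on the cylinder

We first build an exactly solvable dynamics on piecewise lightlike curves, and then flatten the curves.

### 5.1. Zero winding

**Lemma 5.1.** *We have $Q_I\otimes Q_J=\int^\oplus X(w)\,dw$, where each $X(w)$ is positive and $X(w)^{is}$ is strongly continuous in $w$.*

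*Proof.* The two factors of $Q_I^{is}\otimes Q_J^{is}$ have equal charges, so this operator commutes with $w$. Suppose that $|J|<2\pi$. Conjugation by $e^{ikc_-}$ adds $-kv/2$ to $\varphi^-(v)$. On $J$, the function $v$ agrees with a smooth periodic function of mean zero. So on $\mathcal M(J)$ the same automorphisms are implemented by a one-parameter group of oscillator Weyl operators.

On the other hand, $e^{ikc_-}$ is the product of $e^{ikc/2}$ and a translation of $w$. Hence $X(w)=G_wXG_w^*$ for almost every $w$, where $X$ is a fixed positive operator and $G_w$ is a strongly continuous unitary group on $\mathcal H$. If $|J|=2\pi$, split $J$ in two and use additivity and the first identity of Lemma A.1. ∎

Identities between bounded operators with strongly continuous fibers hold in the fiber $w=0$. So the unitaries $S_D=g(mX_D)$ have the following properties.

- If $D$ is cut by a null line into an earlier part $D_1$ and a later part $D_2$, then $S_D=S_{D_2}S_{D_1}$, by (4.1).
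- If $D$ and $D'$ are spacelike separated, then $X_D$ and $X_{D'}$ commute, because the two phases from (4.2) cancel.
- $T_0(q)X_DT_0(q)^*=X_{D+q}$. In particular $X_D$ does not depend on the lift of $D$, since $e^{2\pi iP}=1$.

### 5.2. Staircases

A *staircase* is the graph of a periodic piecewise linear function $t(x)$ with slopes $\pm1$. Let $\Sigma'$ be a staircase lying above $\Sigma$. The region between them is a finite union of cells of a null grid, whose sides we take shorter than $2\pi$.

Index the cells of the lifted grid by $\mathbb Z^2$. Say that one cell precedes another if this holds in both indices for some lifts. Incomparable cells are spacelike separated. Let $S(\Sigma',\Sigma)$ be the product of the $S_D$ over the region, with later cells on the left.

Two admissible orderings differ by exchanges of adjacent incomparable cells, so the product does not depend on the ordering. By the cutting property, it does not depend on the grid. It satisfies $S(\Sigma'',\Sigma')S(\Sigma',\Sigma)=S(\Sigma'',\Sigma)$, and we use this rule to define it for all pairs of staircases.

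It follows that $T_\Sigma(q)=S(\Sigma,\Sigma+q)T_0(q)$ is a representation of the translations of the cylinder, and
$$S(\Sigma',\Sigma)\,T_\Sigma(q)=T_{\Sigma'}(q)\,S(\Sigma',\Sigma).\tag{5.1}$$
Let $\{u_j\}\times J_j$ be the edges of $\Sigma$ on which $u$ is constant. For small $s>0$,
$$T_\Sigma(s,0)^*=e^{-isL^+}\prod_jS_{[u_j,u_j+s]\times J_j},\tag{5.2}$$
and similarly in the other direction. The right side is strongly continuous in $s$, by §4 and the proof of Lemma 5.1. So we can write $T_\Sigma(u,v)=e^{i(uP_\Sigma^++vP_\Sigma^-)}$. Put $H_\Sigma=P_\Sigma^++P_\Sigma^-$.

### 5.3. The Hamiltonian of a staircase

**Lemma 5.2.** *The operators $P^\pm_\Sigma$ are nonnegative and $H_\Sigma\ge H_0$. For $\psi\in D(H_\Sigma^{1/2})$ and every test function $\xi$,*
$$H_\Sigma[\psi]\ge H_0[\psi]+\mu\big(2\operatorname{Re}\langle\eta_\Sigma(\xi),\psi\rangle-\|\xi\|^2\big).\tag{5.3}$$
*For $\psi\in\mathcal C$,*
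$$H_\Sigma[\psi]\le H_0[\psi]+\mu\int_0^{2\pi}\|\mathbf AT_0(q(x))^*\psi\|^2dx.\tag{5.4}$$

*Proof.* By symmetry it suffices to prove the corresponding statements for $P_\Sigma^+$. In these, $L^+$ replaces $H_0$, and the integrals run over the edges $\{u_j\}\times J_j$, on which $|dx|=\frac12|dv|$.

We first work on $\mathcal K\otimes\mathcal K$, with $W_j=\frac\mu2Q_{J_j}$. For small $s,s',\epsilon$, the operators $B_\epsilon(u_j+s,W_j)$ and $B_\epsilon(u_k+s',W_k)$ commute when $j\ne k$. So the time-ordered exponential of their sum factorizes. Letting $\epsilon\to0$, we get $L+\sum_jB_\epsilon(u_j,W_j)\to\hat P\ge0$, where for small $s$,
$$e^{-is\hat P}=e^{-isL}\prod_jg\big(m\,Q_{[u_j,u_j+s]}\otimes Q_{J_j}\big).$$
By Lemma 5.1 and (5.2), the fibers $\hat P(w)$ are strong resolvent continuous, and $\hat P(0)=P_\Sigma^+$.

Lemma 3.4 and item 1 of Theorem 2.1 give the analogue of (5.4) for $\hat P$ on $\mathcal C\otimes\mathcal C$. It extends to general Gaussian functions of $(c_+,c_-)$, since these are superpositions of product Gaussians with a Gaussian weight.

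For a chiral test vector $\xi^+$ and a chiral test function $\xi^-$ on $J_j$,
$$\big\langle e^{iu_jL}A^*\xi^+\otimes\eta_{J_j}(\xi^-),\psi\big\rangle=\big\langle\xi^+\otimes Q_{J_j}^{-1/2}\eta_{J_j}(\xi^-),\ (Ae^{-iu_jL}\otimes Q_{J_j}^{1/2})\psi\big\rangle .$$
By Lemma 4.2, the map $\xi^-\mapsto Q_{J_j}^{-1/2}\eta_{J_j}(\xi^-)$ is a linear contraction. So Lemma 3.4 gives the analogue of (5.3) for $\hat P$ and finite sums of such tensor products. By (3.3), it extends to test functions whose zero mode factors are arbitrary vectors in $D(e^{b(c_++c_-)})$.

It remains to pass to $w=0$. Let $\omega\in L^2(dw)$ be a unit vector, and let $|\omega|^2$ concentrate at $0$. For (5.4), take $\omega$ Gaussian, apply the upper bound to $\omega\otimes\psi$, and use (M1) for $\hat P(w)\to\hat P(0)$.

For (5.3), take $\omega$ with shrinking compact support. Fix $\psi'\in\mathcal H$ and put $\psi_w=(1+\hat P(w))^{-1}\psi'$. Apply the lower bound to the vector $\omega(w)\psi_w$ and the test function $\omega\otimes\xi$. Both $\psi_w$ and $\hat P(w)[\psi_w]$ are continuous in $w$, and the free energy is lower semicontinuous. The pairing converges, because $\psi_w$ is bounded in $D((N^+)^{1/2})$ and the test functional is continuous in $w$ in the dual norm, by (3.3). This proves the lower bound on $D(P_\Sigma^+)$, which is a form core. ∎

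Let $\Sigma_n$ be the graph of $t=\operatorname{dist}(x,2^{1-n}\pi\mathbb Z)$. Thus $\Sigma_0$ is the boundary of the future of the origin, and every $\Sigma_n$ passes through the origin.

**Proposition 5.3.** *$H_{\Sigma_n}\to H$ as $n\to\infty$.*

*Proof.* Condition (M2) on $\mathcal C$ follows from (5.4). For (M1), let $\psi_n\to\psi$ weakly. Passing to a subsequence, we may assume that $H_{\Sigma_n}[\psi_n]$ has a finite limit. Then $\psi_n\to\psi$ weakly in $D(H_0^{1/2})$. By (5.3) and Lemma 3.2, the limit is at least
$$H_0[\psi]+\mu\big(2\operatorname{Re}\langle\eta_\flat(\xi),\psi\rangle-\|\xi\|^2\big)$$
for every test function. By Lemma 3.5 it is at least $H[\psi]$. ∎

### 5.4. Transport of the field

Let $\mathcal E_\Sigma=D(H_\Sigma^{1/2})\cap D(c)\subseteq\mathcal E_0$, with its graph norm. By an *averaged field* we mean $\phi_0(f)$, where $f(u,v)$ is a product of two smooth compactly supported probability densities. By (4.2), $X_D$ commutes with averaged fields supported in a diamond spacelike to $D$.

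**Lemma 5.4.** *Let $S=S(\Sigma',\Sigma)$.*

1. *$S$ maps $\mathcal E_\Sigma$ boundedly onto $\mathcal E_{\Sigma'}$. If $S$ commutes with an averaged field $\phi_0(f)$, the bound depends only on $f$.*
2. *If $q\in\Sigma\cap\Sigma'$, then $S^*\phi_0(q)S=\phi_0(q)$ on $\mathcal E_\Sigma$.*
3. *Let $D$ have sides shorter than $2\pi$, lower edges on $\Sigma$, and top vertex $q$. Then $\mathcal E_\Sigma\subseteq D(\ell(mX_D))$, and on $\mathcal E_\Sigma$,*
$$S_D^*\phi_0(q)S_D=\phi_0(q)-b^{-1}\ell(mX_D).$$

*Proof.* By (5.1), $H_{\Sigma'}[S\psi]=H_\Sigma[\psi]$. Also, $\phi_0(f)-c$ is bounded relative to $H_0^{1/2}$. These two facts give the bound when $S$ commutes with $\phi_0(f)$. A single cell commutes with some averaged field, so item 1 follows by crossing one cell at a time.

For item 2 we again cross one cell at a time, through staircases containing $q$. All these cells lie in $q+[0,2\pi]\times[-2\pi,0]$. Hence $q$ is a limit of points spacelike to each of them. Let $f$ concentrate at $q$ through such points, and use the continuity of $\sigma(q)$.

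For item 3, let $f$ be supported just to the future of $q$. By (4.2), $e^{is\phi_0(f)}X_De^{-is\phi_0(f)}=e^{\pi\gamma s}X_D$. Therefore
$$S_D^*e^{is\phi_0(f)}S_De^{-is\phi_0(f)}\psi=g(mX_D)^*\,g(me^{\pi\gamma s}X_D)\psi .$$
For $\psi\in\mathcal E_\Sigma$, both $\psi$ and $S_D\psi$ lie in $D(\phi_0(f))$, so the left side is differentiable at $s=0$. By (2.5) and the spectral theorem, $\psi\in D(\ell(mX_D))$ and the derivative is $-i\pi\gamma\hbar^{-1}\ell(mX_D)\psi$. Since $\pi\gamma/\hbar=1/b$, letting $f$ concentrate at $q$ gives the claim. ∎

### 5.5. Proofs of the main theorems

*Proof of Theorem 2.2.* Let $Z_n=S(\Sigma_n,\Sigma_0)$. For $n\ge1$ we can pass from $\Sigma_1$ to $\Sigma_n$ in two steps, changing the curve first over $0\le x\le\pi$ and then over $\pi\le x\le2\pi$. Each step commutes with a fixed averaged field placed over the other arc. By Lemma 5.4, the maps $Z_n:\mathcal E_{\Sigma_0}\to\mathcal E_{\Sigma_n}$ and their inverses are bounded uniformly in $n$.

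The embedding $\mathcal E_0\subseteq\mathcal H$ is compact. So $(Z_n\psi)$ is precompact for $\psi\in\mathcal E_{\Sigma_0}$, and by (5.4), $(Z_n^*\psi)$ is precompact for $\psi\in\mathcal C$. Along a subsequence, both $Z_n$ and $Z_n^*$ converge strongly. The limit $Z$ is therefore unitary.

By (5.1) and Proposition 5.3, $ZH_{\Sigma_0}Z^*=H$. A rotation $q$ by a dyadic multiple of $2\pi$ preserves $\Sigma_n$ for large $n$, and then $T_{\Sigma_n}(q)=T_0(q)=T(q)$. By continuity,
$$ZT_{\Sigma_0}(q)Z^*=T(q)\qquad\text{for all }q .$$
The region between $\Sigma_0$ and $\Sigma_0+(s,0)$ is $[0,s]\times[0,2\pi]$, and similarly in the other direction. This proves (2.7).

The uniform bounds, together with (5.4) and the density of $\mathcal C$ in $\mathcal E$, show that $Z\mathcal E_{\Sigma_0}=\mathcal E$. Put $Z_\Sigma=ZS(\Sigma_0,\Sigma)$. Then $Z_\Sigma\mathcal E_\Sigma=\mathcal E$, and
$$T(q)Z_\Sigma=Z_{\Sigma+q}T_0(q).\tag{5.5}$$
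Since $T_0(q)\mathcal E_\Sigma=\mathcal E_{\Sigma+q}$, it follows that $T(q)$ preserves $\mathcal E$.

By item 2 of Lemma 5.4, $Z_n^*\phi_0(0)Z_n=\phi_0(0)$ on $\mathcal E_{\Sigma_0}$. For $\psi$ in this space, $Z_n\psi$ converges in norm and $\sigma(0)Z_n\psi$ converges weakly, along our subsequence. So $Z^*\phi_0(0)Z=\phi_0(0)$. Translating by (5.5) and using item 2 again, we obtain
$$Z_\Sigma^*\,\phi(q)\,Z_\Sigma=\phi_0(q)\qquad\text{whenever }q\in\Sigma .\tag{5.6}$$

Now let $D=[0,u]\times[0,v]$, and let $\Sigma$ be obtained by pushing $\Sigma_0$ across $D$. Then $(u,v)\in\Sigma$ and $Z_\Sigma=ZS_D^*$. Equation (5.6) and item 3 of Lemma 5.4 give (2.6). ∎

*Proof of Theorem 2.3.* Choose a staircase $\Sigma$ containing the lower edges of $D$, and put
$$Y_D=Z_\Sigma\,mX_D\,Z_\Sigma^* .$$
Two such staircases differ by cells spacelike to $D$, so the choice does not matter. Since $S_D$ commutes with $X_D$, a staircase containing the upper edges of $D$ may be used as well.

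The free field satisfies (2.8) with right side zero. Hence (2.8) follows from (5.6) and item 3 of Lemma 5.4. Covariance follows from (5.5). The lower edges of two spacelike separated diamonds lie on a common staircase, so their operators commute.

For the last assertion, take a staircase $\Sigma$ containing the lower edges of the left and right diamonds. It also contains the upper edges of the bottom one. Thus $Y_\downarrow,Y_l,Y_r$ are the conjugates of $mX_\downarrow,mX_l,mX_r$ by the same unitary $Z_\Sigma$, and the Weyl relations follow from Theorem 2.1. Pushing $\Sigma$ across the left and right diamonds gives
$$Y_\uparrow=G^*Z_\Sigma\,mX_\uparrow\,Z_\Sigma^*G .$$
Finally, for $I\le I'$ and $J\le J'$,
$$Q_{I'}^{is}\otimes Q_{J'}^{is}=(Q_{I'}^{is}\otimes Q_J^{is})(Q_I^{-is}\otimes Q_J^{-is})(Q_I^{is}\otimes Q_{J'}^{is}).$$
So $X_\uparrow^{is}=X_r^{is}X_\downarrow^{-is}X_l^{is}$, and (2.9) follows. ∎

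## Appendix. The quantum dilogarithm

The functions (2.5) are holomorphic on $\mathbb C\setminus(-\infty,0]$. We have $|g|=1$ on $[0,\infty)$, and $|g|\le1$ in the lower half-plane, where $\operatorname{Im}\ell<0$. Since $b<1$, we have $\int_0^\infty a^{b^2}(1+a)^{-2}da=\hbar/\kappa$. Hence
$$|1-g(\kappa x)|\le x\quad(x\ge0),\qquad g(\kappa x)=1-ix+o(x)\quad(x\to0,\ \operatorname{Re}x\ge0).\tag{A.1}$$
For $f\in C_c^\infty(0,\infty)$ put $g_f(x)=\int f(\lambda)g(\lambda x)\,d\lambda$. Since $\ell(x)\to\infty$ and $0\le x\ell'(x)\le1$, an integration by parts gives
$$g_f(x)\to0\qquad\text{as }x\to\infty .\tag{A.2}$$

The function $\mathsf g(z)=g(e^z)$ equals $1/\Phi_b(z/2\pi b)$, where $\Phi_b$ is Faddeev's function. We use the following standard properties [8, 9].

- $\mathsf g$ is holomorphic and has no zeros for $|\operatorname{Im}z|<\pi+\hbar/2$, and $\mathsf g(z+i\hbar/2)=(1+e^z)\,\mathsf g(z-i\hbar/2)$.
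- Uniformly for $|\operatorname{Im}z|\le\hbar/2$, $\mathsf g\to1$ as $\operatorname{Re}z\to-\infty$. As $\operatorname{Re}z\to+\infty$, $\mathsf g/\mathsf g_\infty$ tends to a nonzero constant, where $\mathsf g_\infty(z)=e^{-iz^2/2\hbar}$.
- (Pentagon identity.) If $(U,V)$ is a Weyl pair and $R=e^{\log V-\log U}$, then $g(U)g(R)=g(R)g(V)g(U)$.

The next two lemmas are versions of known results on the quantum exponential function [22]. We include proofs because we need them for form sums and for all $\hbar<2\pi$.

**Lemma A.1.** *For a Weyl pair, $U\dot+V=g(R)^*Ug(R)$ and $g(U\dot+V)=g(V)g(U)$.*

*Proof.* By the Stone–von Neumann theorem we may take $\log R=z$ and $\log U=i\hbar\partial_z$ on $L^2(\mathbb R,dz)$. Then $D(U^{1/2})$ is the Hardy space of the strip $0<\operatorname{Im}z<\hbar/2$, on which $U^{1/2}f=f(\cdot+i\hbar/2)$. Also $V=\mathsf g_\infty^*U\mathsf g_\infty$.

In this strip $|\mathsf g|$ is comparable to $1+|\mathsf g_\infty|$. So $\mathsf gf\in D(U^{1/2})$ if and only if $f\in D(U^{1/2})\cap D(V^{1/2})$. On the upper edge, $|\mathsf g_\infty|^2=e^{\operatorname{Re}z}$, and the difference equation gives $|\mathsf g|^2=1+e^{\operatorname{Re}z}$. Thus $U[\mathsf gf]=U[f]+V[f]$. This proves the first identity, and the second follows from the pentagon identity. ∎

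**Lemma A.2.** *Let $S(\lambda)$, $\lambda>0$, be a strongly continuous family of unitaries on a separable Hilbert space. Suppose that $S(U\dot+V)=S(V)S(U)$ for every Weyl pair on an auxiliary space. Then there is a unique nonnegative self-adjoint operator $Q$ with $S(\lambda)=g(\lambda Q)$ for all $\lambda$. It is affiliated with the von Neumann algebra generated by the $S(\lambda)$.*

*Proof.* By Lemma A.1, the hypothesis can be written as $S(U)g(R)S(U)^*=g(R)S(V)$. Apply it to the Weyl pair $(U/\epsilon,\lambda V)$. With $R_\epsilon=\epsilon\,S(U/\epsilon)RS(U/\epsilon)^*$, we get
$$g(\lambda R_\epsilon)=g(\lambda\epsilon R)S(\lambda V)\longrightarrow S(\lambda V)$$
strongly as $\epsilon\to0$. The adjoints converge too, since the limit is unitary.

By (A.1) and (A.2), the functions $g_f$ belong to $C_0([0,\infty))$, separate points, and have no common zero. So they generate this $C^*$-algebra, and $F(R_\epsilon)$ converges strongly for every $F\in C_0([0,\infty))$. The limit is a representation that sends $g_f$ to $\int f(\lambda)S(\lambda V)\,d\lambda$. It is nondegenerate because $S$ is unitary and strongly continuous. It is therefore the functional calculus of a nonnegative self-adjoint operator $R_0$, and $g(\lambda R_0)=S(\lambda V)$ for all $\lambda$.

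Decompose $R_0$ over the spectrum of $V$. For almost every $v>0$ we have $S(\lambda v)=g(\lambda R_0(v))$ for all rational $\lambda>0$, and hence for all $\lambda>0$. Fix one such $v$ and put $Q=R_0(v)/v$. Uniqueness and affiliation hold because the $g_f$ generate $C_0([0,\infty))$. ∎
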